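\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{defi-theo}[prop]{Definition-Theorem}
\newtheorem{defi-prop}[prop]{Definition-Proposition}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Ao}{\mathbb A^1}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\M}{\mathsf M}
\newcommand{\T}{\mathsf T}
\newcommand{\barM}{\overline M}
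\newcommand{\olog}{\omega^{\log}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\cofib}{cofib}
\newcommand{\sHom}{\mathcal Hom}

\title{Witten's top Chern class via exponential motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Witten's top Chern class of a Landau--Ginzburg space in stable motivic homotopy theory, integrally, in all sectors, and over every base on which the potential is non-degenerate. The group may be non-abelian and the potential may have lower order terms. The state spaces are exponential motives. We prove a duality theorem for them and verify the axioms of the class, including the composition law at broad nodes. The classes of Chang--Li--Li, Chiodo, Polishchuk--Vaintrob and Kiem--Li, and the narrow class of Fan--Jarvis--Ruan, are realizations of this one. It is strictly finer than these: in genus one it gives the quadratic Milnor number.
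\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to lift Witten's top Chern class to the motivic sphere spectrum, for broad as well as narrow sectors and over an arithmetic base, and to recover the known constructions from the lift.

A Landau--Ginzburg (LG) space consists of a non-degenerate quasi-homogeneous polynomial $W$ on a vector space $V$ and a finite group $G$ of its symmetries. It has a moduli stack $\barM_{g,\ell}(G)$ of $G$-spin curves. The universal curve $\pi:C\to\barM_{g,\ell}(G)$, with markings $\Sigma=\Sigma_1\cup\dots\cup\Sigma_\ell$, carries a bundle $E$ with fiber $V$ and a polynomial map $W:E\to\olog$. At the $i$-th marking, $W$ induces a function $w_i$ on the part $P_i$ of the fiber that is fixed by the monodromy. The marking is narrow if $P_i=0$, and broad otherwise.

For $W=x^r$, Witten \cite{Wi} proposed to use $W$ to define a top Chern class of the complex $R\pi_*E[1]$. Its axioms were formulated in \cite{JKV}, and it was constructed by Polishchuk--Vaintrob \cite{PV1}, Chiodo \cite{Ch} and Mochizuki \cite{Mo}. For general LG spaces there are the analytic theory of Fan--Jarvis--Ruan \cite{FJR1,FJR2} and the matrix factorization theory of \cite{PV2}, which was extended to gauged linear sigma models in \cite{FK}. Chang, Li and Li \cite{CLL} used cosection localization \cite{KL1} to construct the class in the Chow group, over $\CC$, for diagonal $G$ and narrow markings. Their main theorem identifies it with the classes of Polishchuk--Vaintrob, Chiodo and Fan--Jarvis--Ruan. Kiem and Li \cite{KL2} extended the construction to broad markings in singular homology; see also \cite{CKL}. The algebraic comparison was generalized in \cite{KO,OS}, and cosection localization was extended to oriented intersection theories in \cite{KP}. Virtual classes with values in the motivic sphere spectrum, in the absence of a cosection, are due to Levine \cite{Le}.

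We treat every family $\cC=(C,\Sigma,E,W)$ over a base $S$ in which the leading part of $W$ is non-degenerate; we call it an LG curve (Definition \ref{LGcurve}). The base may have positive or mixed characteristic. Let $\SH(S)$ be the stable motivic homotopy category and let $\Exp(S)$ be its exponential version \cite{KS,GPL}. A scheme $Y$ over $S$ with a function $h$ has a compactly supported cohomology $\M(Y,h)\in\Exp(S)$. We put
\[
K=R\pi_*E(-\Sigma),\qquad \cH_i=\M(P_i,w_i),
\]
and denote by $\T(K)$ the inverse of the Thom spectrum of $K$.

\begin{defi-theo}\label{thmA}
Every LG curve $\cC$ over $S$, in particular the universal one over $\barM_{g,\ell}(G)$, has a canonical Witten's top Chern class
\[
c(\cC):\one\lra \T(K)\otimes\cH_1\otimes\dots\otimes\cH_\ell\qquad\text{in }\Exp(S).
\]
It is compatible with base change, disjoint unions, sums of potentials and forgetting tails. It satisfies the composition law at every node, narrow or broad, and the pairing in this law is perfect. When all markings are narrow it gives a class $\one\to\T(K)$ in $\SH(S)$, which is the Euler class of $R^1\pi_*E$ in the concave case.
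\end{defi-theo}

No integer is inverted in the coefficients, and no invariants are taken in the state spaces. Our comparison theorem is the following. In it the earlier constructions are applied to a homogeneous chart $(s,\sigma)$, which is a two-term resolution of $R\pi_*E$ together with an extension of the cosection (Definition \ref{chart}).

\begin{theo}\label{thmB}
Suppose $W$ is quasi-homogeneous.
\begin{enumerate}
\item Over $\CC$, and in all sectors, the Betti realization of $c(\cC)$ is the stable homotopy class of the finite dimensional Witten map. In narrow sectors its homology class is $(-1)^{\rank K}$ times the class of Fan--Jarvis--Ruan.
\item Over $\CC$, and in all sectors, $c(\cC)$ induces the cosection localized Gysin map of Kiem--Li. In narrow sectors its image in the Chow group is the class of Chang--Li--Li, and hence that of Polishchuk--Vaintrob.
\item Over a regular scheme with an ample line bundle, and in all sectors, the image of $c(\cC)$ in $K$-theory is given by the Koszul factorization of Polishchuk--Vaintrob. In narrow sectors it is the class of Chiodo.
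\end{enumerate}
\end{theo}

For broad markings we do not compare the finite dimensional Witten map with the moduli spaces of solutions used in \cite{FJR2}, and we do not discuss Hochschild homology.

The class of \cite{CLL} depends only on $G$ and the weights. One may ask whether the same is true of its lift, and whether the class exists over all of $\operatorname{Spec}\ZZ$. Both answers are negative.

\begin{theo}\label{thmC}
\begin{enumerate}
\item Over a perfect field $k$, the class of the trivial spin structure on an elliptic curve is the quadratic Milnor number of $W$ in $\GW(k)$, up to a unit independent of $W$. So is the Euler characteristic of $\M(V,W)$. Over $\RR$ the class distinguishes $x^4+y^4$ from $x^4-6x^2y^2+y^4$.
\item Let $G$ be diagonal, and let all weights be less than half the degree of $W$. Then the narrow class does not extend over any prime dividing $|G|$, even in $K$-theory.
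\end{enumerate}
\end{theo}

Thus for $W=x^r$, $r\ge3$, our base $\ZZ[1/r]$ is optimal. We leave open the primes that do not divide $|G|$ and at which $W$ degenerates.

Here is the idea of the construction. A chart is a complex $s:A\to B$ representing $R\pi_*E$, with an evaluation map $\ev:A\to\bigoplus P_i$ and a polynomial map $\sigma:A\to B^\vee$. The residue theorem takes the form $\sigma(s)=\sum w_i\circ\ev$, and the non-degeneracy of $W$ makes
\[
f=(s,\sigma):A\lra B\oplus B^\vee
\]
a \emph{finite} morphism. So $f$ pulls back compactly supported cohomology. The exponential motive of $B\oplus B^\vee$ with its quadratic form is $\T(B)$, and $c(\cC)$ is the pullback of its generator. The axioms then follow from the functoriality of pullback. The perfectness of the pairing follows from an explicit homotopy, so that neither a compactification nor resolution of singularities is needed.

The pair $(s,\sigma)$ was first treated as a section of a quadratic bundle in \cite{PV1}; see also \cite{OT}. Lemma \ref{dimred} is a form of dimensional reduction \cite{KS,Da}, which Kinjo \cite{Ki} related to virtual classes. The $\ell$-adic prototype of Theorem \ref{dual} is due to Deligne \cite[\S8]{De}. A formula related to Theorem \ref{thmC}(1), for degenerations of projective hypersurfaces, is proved in \cite{LPS}. The blow-up arguments of \S5 follow \cite{KL1,CLL,OS}.

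The paper has four further sections. LG curves and their charts are introduced in \S2, and the class is constructed in \S3. The axioms and the free case are treated in \S4. Theorem \ref{thmB} and Theorem \ref{thmC}(2) are proved in \S5.

\section{Generalized spin curves and their charts}

\subsection{Conventions}
A \emph{base} is a noetherian algebraic stack of finite dimension with affine diagonal and with the resolution property: every coherent sheaf is a quotient of a vector bundle. We identify a vector bundle with its total space. A \emph{tower} $S'\to S$ is a finite composite of torsors under vector bundles. We say that a statement holds \emph{over a tower} if it holds after pulling back to some tower. The next lemma lets us argue as if $S$ were affine.

\begin{lemm}\label{tower}
Let $S$ be a base.
\begin{enumerate}
\item If $\cF\to\cG$ is a surjection of quasi-coherent sheaves, then any global section of $\cG$ lifts to $\cF$ over a tower.
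\item If $\cG^\bullet$ is a bounded complex of quasi-coherent sheaves, then any class in $H^0(S,\cG^\bullet)$ is represented by a global cocycle over a tower.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) The section gives a surjection $\cF\times_\cG\cO_S\to\cO_S$. Choose a vector bundle $U\to\cF\times_\cG\cO_S$ that still surjects to $\cO_S$. The preimage of $1$ in $U$ is a torsor under a vector bundle, and its tautological section gives the lift.

(2) Every class in $H^i(S,\cF)$, with $i>0$ and $\cF$ quasi-coherent, vanishes over a tower. Indeed, if $v$ is an atlas by an affine scheme, then $\cF$ embeds in the acyclic sheaf $v_*v^*\cF$. So the class is the boundary of a class of degree $i-1$ of the quotient. We apply (1) if $i=1$, and induction otherwise. A class in $H^0(S,\cG^\bullet)$ has a leading term in some $H^i(S,\cG^{-i})$ for the stupid filtration. After killing these terms for decreasing $i>0$, the class comes from $\cG^{\ge0}$, that is, from a global cocycle.
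\end{proof}

In particular, exact sequences of vector bundles split over a tower.

\subsection{LG curves}
Twisted curves are proper, tame and balanced, as in \cite{AV}. They need not be connected or stable. We write $\olog$ for the pullback of the log-dualizing sheaf of the coarse curve. A point is \emph{ordinary} if it is neither a node nor a marking.

Fix an integer $d>1$. A graded bundle is a vector bundle $N=\bigoplus_{0<\delta<d}N_\delta$, and linear functions on $N_\delta$ have degree $\delta$. A polynomial on $N$ with values in a line bundle is \emph{non-degenerate} if it has degree at most $d$ and, on each geometric fiber of $N$, its part of degree $d$ has no critical point other than the origin. It is quasi-homogeneous if it equals its part of degree $d$.

\begin{defi}\label{LGcurve}
An \emph{LG curve} $\cC=(C,\Sigma,E,W)$ over a base $S$ consists of a twisted curve $\pi:C\to S$ with markings $\Sigma=\coprod\Sigma_i$, a graded bundle $E$ on $C$, and a non-degenerate polynomial $W\in\Gamma(C,\Sym E^\vee\otimes\olog)$.
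\end{defi}

The sheaf $P_i=\pi_*(E|_{\Sigma_i})$ is a graded bundle on $S$, whose fiber is the fixed space of the monodromy. The residue of $W$ is a function $w_i$ on $P_i$. It is non-degenerate, because the differential of an invariant polynomial at a fixed vector vanishes on the moving part of the fiber. We put $P=\bigoplus P_i$ and $w=\sum w_i$. There is an exact triangle
\begin{equation}\label{tri}
K=R\pi_*E(-\Sigma)\lra R\pi_*E\lra P .
\end{equation}

The sheaf $\olog(-\Sigma)$ pushes forward to the dualizing sheaf of the coarse curve. Hence there is a trace $\tr:R^1\pi_*\olog(-\Sigma)\to\cO_S$. We normalize it so that it sends the class of a polar part at ordinary points to minus its residue. A section $\rho$ of $E$, defined after any base change, gives the cosection
\[
\sigma_\rho:R^1\pi_*E(-\Sigma)\lra\cO,\qquad \xi\longmapsto\tr\bigl(dW(\rho)\cdot\xi\bigr).
\]
For narrow markings this is, up to sign, the cosection of \cite[\S3.2]{CLL}. Over a geometric point, testing on simple poles shows that
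\begin{equation}\label{serre}
\sigma_\rho=0\ \Longrightarrow\ dW(\rho)=0 .
\end{equation}

\subsection{Moduli of $G$-spin curves}
Let $k$ be a noetherian ring of finite dimension. An \emph{LG space} over $k$ consists of a graded free module $V$ whose weights have no common divisor, a non-degenerate quasi-homogeneous $W$ on $V$, and a finite \'etale group scheme $G\subset GL(V)$. We require that $|G|$ be invertible in $k$, that $G$ preserve $W$ and the grading, and that $G$ contain the subgroup $\mu_d$ of the grading torus $\Gm$.

The group $\Gamma=G\cdot\Gm$ scales $W$ by a character $\chi$. A $G$-spin curve is a twisted curve with a $\Gamma$-torsor $\cP$ and an isomorphism $\chi_*\cP\cong\olog$. It is stable if the coarse curve is stable and $C\to B\Gamma$ is representable. For diagonal $G$ this is the notion of \cite{PV2,CLL}. The bundle $E=\cP\times_\Gamma V$ makes it an LG curve.

Stable $G$-spin curves are twisted stable maps to a $G$-gerbe over the universal stable curve. So by \cite{AV}, as in \cite[Thm.~2.2.6]{FJR1}, they form a proper Deligne--Mumford stack $M=\barM_{g,\ell}(G)$ over $k$. It is quasi-finite over $\barM_{g,\ell}$ and \'etale over the stack of twisted curves.

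Let us check that $M$ is a base. For large $m$, stabilizers act faithfully on the bundle
\[
\pi_*(\olog)^{m}\ \oplus\ T_{M/k}\ \oplus\ \pi_*\bigl(E\otimes(\olog)^m\bigr).
\]
Indeed, the first summand detects automorphisms of the coarse curve. The second detects the remaining automorphisms of the twisted curve, which rotate the smoothing parameters of the nodes \cite{Ol}. The third detects automorphisms of $\cP$. So the frame bundle is an algebraic space. By Chevalley's theorem, applied to a finite cover of $M$ by a scheme, it is affine over the projective coarse space of $\barM_{g,\ell}$. Thus $M$ is the quotient by a general linear group of a scheme with a linearized ample bundle, and it has the resolution property \cite[\S2]{To}.

\subsection{Charts}
We fix an LG curve over $S$. In this subsection, linear maps preserve the gradings.

A \emph{presentation} is a complex $F=[s:A\to B]$ of graded bundles in degrees $0$ and $1$, with a surjection $\ev:A\to P$ and an isomorphism between $F\to P$ and $R\pi_*E\to P$ as objects over $P$ in the derived $\infty$-category. Put $A_0=\ker(\ev)$. By \eqref{tri} the complex $[A_0\to B]$ is identified with $K$. So, after any base change, points $a\in A$ with $s(a)=0$ correspond to sections $\rho$ of $E$, and $B$ surjects to $R^1\pi_*E(-\Sigma)$. In this way we view $\sigma_\rho$ as a linear form on $B$. To \emph{stabilize} a presentation is to add a complex $[\mathrm{id}:N\to N]$ on which $\ev$ is zero.

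\begin{lemm}\label{pres}
The following hold over a tower.
\begin{enumerate}
\item A presentation exists.
\item The given isomorphism between two presentations $F$ and $F'$ is represented by a chain map $\varphi:F\to F'$ with $\ev'\circ\varphi=\ev$.
\item After stabilizing $F$ and $F'$, we can take $\varphi$ to be an isomorphism of complexes.
\end{enumerate}
\end{lemm}

\begin{proof}
We may treat each weight separately.

(1) The complex $R\pi_*E$ is perfect of amplitude $[0,1]$, so it is represented by a two-term complex of bundles. By Lemma \ref{tower} its morphism to $P$ is a chain map over a tower. We make this map surjective by adding $[\mathrm{id}:P\to P]$, mapped to $P$ by the identity.

(2) The map $\sHom^\bullet(F,F')\to\sHom^\bullet(F,P)$ is surjective in every degree. So its fiber product $\cG^\bullet$ with the map $\cO_S\to\sHom^\bullet(F,P)$ given by $\ev$ is a homotopy fiber product. A morphism over $P$ is a class in $H^0(S,\cG^\bullet)$ lying over $1\in H^0(S,\cO_S)$. We apply Lemma \ref{tower}(2).

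(3) Stabilize $F$ by $N=A_0'$, and extend $\varphi$ by the inclusion $A'_0\subset A'$ and by $s'|_{A'_0}$. Now $\varphi$ is surjective in degree $0$. As it is a quasi-isomorphism, it is also surjective in degree $1$, and its kernel has the form $[\mathrm{id}:N'\to N']$. This kernel is killed by $\ev$. A retraction onto $N'$ in degree $1$ splits it off as a complex.
\end{proof}

\begin{defi}\label{chart}
A \emph{chart} is a presentation with a polynomial map $\sigma:A\to B^\vee$, whose component in $B_\delta^\vee$ has degree at most $d-\delta$, such that
\begin{enumerate}
\item[(C1)] $\sigma(a)(s(a))=w(\ev(a))$ as functions on $A$;
\item[(C2)] $\sigma(a)=\sigma_\rho$ at every geometric point $a$ of $s^{-1}(0)$, where $\rho$ corresponds to $a$.
\end{enumerate}
\end{defi}

A chart is stabilized by extending $\sigma$ by zero. The parts of $\sigma$ of degree exactly $d-\delta$ form a chart for the degree $d$ part of $W$; for (C2) this follows by scaling $a$. A chart equal to its leading part is called \emph{homogeneous}.

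\begin{prop}\label{exist}
Over a tower, every presentation underlies a chart.
\end{prop}

\begin{proof}
Let $X=s^{-1}(0)$, and let $\sigma_X\in\Gamma(X,B^\vee)$ be the cosection of the universal section. Consider the map of quasi-coherent $\cO_S$-modules
\[
\sigma\longmapsto\bigl(\sigma(s),\ \sigma|_X\bigr),
\]
defined on polynomial maps that obey the degree bound. By Lemma \ref{tower}(1) it suffices to show that $(w\circ\ev,\sigma_X)$ lies in its image. This is local in the smooth topology, so we may assume that $S$ is affine. A solution for one presentation pulls back to any other along the chain map of Lemma \ref{pres}(2). So we are free to choose the presentation.

Locally on $S$, choose disjoint sections through ordinary points that meet every component of every fiber. Let $D$ be a multiple of their sum with $R^1\pi_*E(D-\Sigma)=0$. We take
\[
A=\pi_*E(D),\qquad B=\pi_*\bigl(E(D)/E\bigr),
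\]
with $s$ the polar part and $\ev$ the restriction to $\Sigma$. Choose coordinates and graded frames of $E$ along the sections. Then $a\in A$ has Laurent expansions $a_++a_-$, and the coefficients of $a_-$ are the components $s_j$ of $s(a)$.

The residue $\Res_DW(a)$ is a polynomial of degree at most $d$ in the Laurent coefficients. It has no term free of the $s_j$, since $W(a_+)$ is regular. So it can be written as
\[
\Res_DW(a)=\Res_D\bigl(dW(a_+)\,a_-\bigr)+\sum_jr_js_j ,
\]
with $r_j$ in the ideal of $X$ and $\deg r_j\le d-\deg s_j$. Put
\begin{equation}\label{res}
\sigma(a)(b)=-\Res_D\bigl(dW(a_+)\,b\bigr)-\sum_jr_j(a)\,b_j .
\end{equation}
The residue theorem gives $w(\ev(a))+\Res_DW(a)=0$, which is (C1). On $X$ the $r_j$ vanish and $a_+=\rho$, so that $\sigma|_X=\sigma_X$.
\end{proof}

\begin{lemm}\label{finite}
For every chart the morphism $f=(s,\sigma):A\to B\oplus B^\vee$ is finite.
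\end{lemm}

\begin{proof}
Let $\sigma^{\mathrm{top}}$ and $W^{\mathrm{top}}$ be the leading parts. A geometric point at which $s$ and $\sigma^{\mathrm{top}}$ vanish is a section $\rho$ with $dW^{\mathrm{top}}(\rho)=0$, by \eqref{serre}. Hence $\rho=0$. So the components of $s$ and $\sigma^{\mathrm{top}}$, which are homogeneous of positive degree, generate an ideal containing all homogeneous functions of large degree. By induction on the degree, the functions of bounded degree generate $\cO_A$ as a module over $\cO_{B\oplus B^\vee}$.
\end{proof}

\section{Exponential motives and Witten's top Chern class}

\subsection{Exponential motives}
We use the category $\SH(S)$ of \cite{Cho}, which is defined for all our bases and is the usual one for schemes. It has the six operations, with $y_!$ and $y^!$ defined for representable separated morphisms $y$ of finite type. Base change, the projection formula, localization, purity and homotopy invariance hold. For smooth $y$ we denote the left adjoint of $y^*$ by $y_\sharp$.

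Let $p:\Ao_S\to S$ be the projection, with sections $i_0$ and $i_1$. Following \cite{KS,GPL}, we give $\SH(\Ao_S)$ the convolution product $\mathrm{add}_!(-\boxtimes-)$. The objects $p^*L$ form a thick tensor ideal, and we put
\[
\Exp(S)=\SH(\Ao_S)/p^*\SH(S).
\]
We need it only as a tensor triangulated category. We regard objects of $\SH(S)$ as objects of $\Exp(S)$ through the tensor functor $i_{0*}$. For $Y$ quasi-affine and of finite type over $S$, and $h:Y\to\Ao_S$, we define
\[
\M(Y,h)=h_!\one_Y\in\Exp(S).
\]
These objects have the following properties.

(E1) A proper morphism $f:Y'\to Y$ induces $f^*:\M(Y,h)\to\M(Y',h\circ f)$. These maps are compatible with composition, with base change, and with the K\"unneth isomorphism $\M(Y,h)\otimes\M(Y',h')\cong\M(Y\times_SY',h+h')$.

(E2) For a vector bundle $N$, the object $\T(N)=\M(N,0)$ is the inverse of the Thom spectrum $\Th(N)$. The assignment $\T$ extends to perfect complexes and is multiplicative in exact triangles \cite[\S16.2]{BH}.

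(E3) Pullback to a tower is fully faithful on $\Exp$. Indeed, $\Exp(S)$ is equivalent to the kernel of $p_\sharp$ in $\SH(\Ao_S)$. Pullback preserves this kernel, and is fully faithful on $\SH(\Ao_S)$ by homotopy invariance.

(E4) Let $f_t:Y'\times\Ao\to Y\times\Ao$ be a proper morphism over $S\times\Ao$ such that $h\circ f_t$ is independent of $t$. Then $f_0^*=f_1^*$. This follows from (E3) for the tower $S\times\Ao$.

For a vector bundle $B$, let $q(b,\beta)=\beta(b)$ be the quadratic form on $B\oplus B^\vee$.

\begin{lemm}\label{dimred}
The restriction $\M(B\oplus B^\vee,q)\to\M(B\oplus0,0)=\T(B)$ is an isomorphism.
\end{lemm}

\begin{proof}
Let $U=B^\vee-0$. By localization, we must show that $\M(B\times_SU,q)=0$. The map $(q,\mathrm{pr}_2):B\times_SU\to\Ao\times U$ is a torsor under the pullback of the bundle $B'=\ker(B_U\to\cO_U)$. So $(q,\mathrm{pr}_2)_!\one$ is the pullback of $\T(B')$ from $U$. By base change, $q_!\one$ lies in $p^*\SH(S)$.
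\end{proof}

We denote the inverse by $\vartheta_B:\T(B)\to\M(B\oplus B^\vee,q)$. It is compatible with base change and with direct sums, because the restriction is.

\subsection{Construction of the class}
Let $\cC$ be an LG curve over $S$, and put $\cH=\M(P,w)=\cH_1\otimes\dots\otimes\cH_\ell$. Over a tower, choose a chart and a splitting $A=A_0\oplus P$. By (C1) we have $q\circ f=w\circ\ev$, and $f$ is finite by Lemma \ref{finite}. So we obtain
\begin{equation}\label{def}
\T(B)\xrightarrow{\ \vartheta_B\ }\M(B\oplus B^\vee,q)\xrightarrow{\ f^*\ }\M(A,w\circ\ev)\cong\T(A_0)\otimes\cH\cong\T(B)\otimes\T(K)\otimes\cH .
\end{equation}

\begin{defi-prop}\label{class}
Witten's top Chern class $c(\cC):\one\to\T(K)\otimes\cH$ is obtained from \eqref{def} by cancelling the invertible object $\T(B)$ and descending to $S$ by (E3). It is independent of all choices.
\end{defi-prop}

\begin{proof}
By (E3), two choices may be compared over any common tower. Two splittings are joined by a line of splittings, so they give the same class by (E4). If $\sigma_0$ and $\sigma_1$ are charts on the same presentation, then $(1-t)\sigma_0+t\sigma_1$ is a chart over $S\times\Ao$. So Lemma \ref{finite} and (E4) show that the class is independent of $\sigma$.

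Stabilizing by $N$ multiplies $f$ by the inclusion $N\to N\oplus N^\vee$. By the definition of $\vartheta_N$, this tensors \eqref{def} with the identity of $\T(N)$, and leaves the class unchanged. Lemma \ref{pres}(3) completes the proof.
\end{proof}

The construction and the proofs in \S\S4.1--4.2 use only (E1)--(E4) and Lemma \ref{dimred}. In positive characteristic they therefore apply equally to the $\ell$-adic cohomology of Artin--Schreier sheaves.

\subsection{The narrow case}
To pass from $\Exp(S)$ to $\SH(S)$, we apply $i_1^*$ to the unit $X\to p^*p_\sharp X$ and define
\[
\Psi(X)=\T(\cO_S)\otimes\cofib\bigl(i_1^*X\to p_\sharp X\bigr),\qquad X\in\SH(\Ao_S).
\]
This exact functor kills $p^*\SH(S)$, so it is defined on $\Exp(S)$. It commutes with base change and with tensoring by objects of $\SH(S)$. Since $p_!=\T(\cO_S)\otimes p_\sharp$, we have $\Psi\circ i_{0*}=\mathrm{id}$. Let $\alpha$ and $\beta$ be morphisms in $\Exp(S)$ between objects of $\SH(S)$. Writing $\alpha\otimes\beta=(\alpha\otimes1)\circ(1\otimes\beta)$, we find
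\begin{equation}\label{mult}
\Psi(\alpha\otimes\beta)=\Psi(\alpha)\otimes\Psi(\beta).
\end{equation}

When all markings are narrow we have $\cH=\one$, and we obtain
\[
\Psi c(\cC):\one\lra\T(R\pi_*E)\qquad\text{in }\SH(S).
\]
For an oriented ring spectrum $\EE$, its image is a class in $\EE^{2m,m}(S)$ with $m=-\rank R\pi_*E$.

\section{Properties of Witten's top Chern class}

\subsection{Base change, products and forgetting tails}

\begin{theo}[Base change and products]\label{basic}
The class $c(\cC)$ commutes with every morphism of bases. The class of a disjoint union of LG curves is the tensor product of their classes. The same holds for the sum $(C,\Sigma,E\oplus E',W+W')$ of two LG curves on one twisted curve.
\end{theo}

\begin{proof}
The pullback of a chart is a chart. In the two other cases the direct sum of charts is a chart. We apply (E1).
\end{proof}

Base change includes restriction to boundary strata, permutation of the markings, and deformation of $W$. By \eqref{mult}, the theorem also holds for the narrow classes $\Psi c(\cC)$.

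\begin{theo}[Forgetting tails]\label{forget}
Let $\cC$ and $\cC'$ be LG curves over $S$. Let $v:C\to C'$ be a morphism that is an isomorphism over a fiberwise dense open $U\subset C'$ whose points are ordinary on both curves. Suppose that $Rv_*E(-\Sigma)\to Rv_*E$ is identified with $E'(-\Sigma')\to E'$, compatibly with the gradings, and that $W=W'$ over $U$. Then $(K,P,w)=(K',P',w')$ and $c(\cC)=c(\cC')$.
\end{theo}

\begin{proof}
The two triangles \eqref{tri} are identified, so $\cC$ and $\cC'$ have the same presentations. In the proof of Proposition \ref{exist}, choose $D$ inside $U$ with $R^1\pi'_*E'(D-\Sigma')=0$. By the projection formula $R^1\pi_*E(D-\Sigma)=0$ as well, and \eqref{res} is the same for both curves. By (C1) and (C2), the functions $w$ and the cosections $\sigma_\rho$ agree. So $\cC$ and $\cC'$ have the same charts.
\end{proof}

This applies to the morphism $\barM_{g,\ell}(G)\to\barM_{g,\ell-1}(G)$ of \cite[\S4.3]{CLL}, defined where the last monodromy is the standard generator of $\mu_d$. In that case $v$ first removes the stack structure at $\Sigma_\ell$ and then contracts an unstable component. Under the first map, both $E$ and $E(-\Sigma_\ell)$ push forward to the pullback of $E'$. Under the second, the structure sheaf and the ideal of the remaining markings have derived direct images $\cO_{C'}$ and $\cO_{C'}(-\Sigma')$.

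\subsection{The composition law}
For a graded bundle $N$ on $S$ with a non-degenerate function $u$, restriction to the diagonal defines a pairing
\begin{equation}\label{pair}
\Delta^*:\M(N,u)\otimes\M(N,-u)\lra\M(N,0)=\T(N).
\end{equation}

Let $\cC$ be an LG curve, and suppose that $C$ is obtained by gluing two markings $\Sigma_\pm$ of a twisted curve $\tilde C$. Let $\nu:\tilde C\to C$ be the gluing map, and let $\tilde\cC$ be the LG curve given by $\nu^*E$ and $\nu^*W$. Both $P_+$ and $P_-$ equal the bundle $N$ of sections of $E$ along the node. The residues on the two branches are opposite, so $w_+=u$ and $w_-=-u$ for some $u$. The triangle $\tilde K\to K\to N$ gives $\T(K)\cong\T(\tilde K)\otimes\T(N)$.

\begin{theo}[Composition law]\label{glue}
The class $c(\cC)$ is the contraction of $c(\tilde\cC)$ by the pairing \eqref{pair}.
\end{theo}

\begin{proof}
Take a chart for $\tilde\cC$, with evaluation map $(\ev,\ev_+,\ev_-):A\to P\oplus N\oplus N$. Let $A'\subset A$ be the subbundle on which $\ev_+=\ev_-$. We claim that the restriction to $A'$ is a chart for $\cC$.

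By the normalization sequence, $R\pi_*E$ is the homotopy fiber product of $R\tilde\pi_*\nu^*E$ and the diagonal $N$ over $N\oplus N$. As $(\ev_+,\ev_-)$ is surjective, this fiber product is $[A'\to B]$, which is therefore a presentation for $\cC$. Condition (C1) holds because $u\circ\ev_+-u\circ\ev_-$ vanishes on $A'$. For (C2) we need that $H^1(\tilde K)\to H^1(K)$ pulls $\sigma_\rho$ back to $\sigma_{\nu^*\rho}$. Both groups are generated by polar parts $b$ at ordinary points, and on these both forms equal $-\Res(dW(\rho)\,b)$. This proves the claim.

Choose a splitting $A=A_0\oplus P\oplus N\oplus N$. The inclusion $A'\to A$ is then $\mathrm{id}\times\Delta$, and the finite map for $\cC$ is $f\circ(\mathrm{id}\times\Delta)$. The theorem follows from (E1).
\end{proof}

We now construct the inverse of the pairing. By Lemma \ref{tower}(1), over a tower there is a polynomial map $\sigma:N\oplus N\to N^\vee$, obeying the degree bound of Definition \ref{chart}, with
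\begin{equation}\label{diff}
\sigma(y,z)(y-z)=u(z)-u(y).
\end{equation}
Differentiating gives $\sigma(y,y)=-du(y)$. So the map $(y,z)\mapsto(y-z,\sigma(y,z))$ is finite, as in Lemma \ref{finite}. Pulling back $\vartheta_N$ along it gives
\[
\kappa:\T(N)\lra\M(N,-u)\otimes\M(N,u).
\]
As before, $\kappa$ is independent of $\sigma$ and descends to $S$. It is the class of a two-pointed rational LG curve for which $R\pi_*E=N$ maps diagonally to $P=N\oplus N$. So the next theorem also gives the normalization of the two-point class.

\begin{theo}[Duality]\label{dual}
The composite
\[
\M(N,u)\otimes\T(N)\xrightarrow{1\otimes\kappa}\M(N,u)\otimes\M(N,-u)\otimes\M(N,u)\xrightarrow{\Delta^*\otimes1}\T(N)\otimes\M(N,u)
\]
is the commutativity constraint. The object $\M(N,u)$ is dualizable, and \eqref{pair} identifies its dual with $\M(N,-u)\otimes\T(N)^{-1}$.
\end{theo}

\begin{proof}
Give $Y=N\oplus N\oplus N^\vee$ the function $h(x,b,\beta)=u(x)+\beta(b)$. By (E1) the composite is $F^*\circ(1\otimes\vartheta_N)$, where
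\[
F:N\oplus N\lra Y,\qquad F(x,z)=\bigl(x,\ x-z,\ \sigma(x,z)\bigr).
\]
Consider the family of automorphisms of $Y$
\[
\Theta_t(x,b,\beta)=\bigl(x-tb,\ b,\ \beta-t\,\sigma(x,x-tb)\bigr).
\]
By \eqref{diff} we have $\sigma(x,x-tb)(tb)=u(x-tb)-u(x)$, so $\Theta_t$ preserves $h$. As $\Theta_0$ is the identity, (E4) lets us replace $F$ by
\[
\Theta_1\circ F:(x,z)\longmapsto(z,\ x-z,\ 0).
\]
This map lands in $\beta=0$. By the definition of $\vartheta_N$, the composite is therefore the pullback along the automorphism $(x,z)\mapsto(z,x-z)$ of $N\oplus N$. The family $(x,z)\mapsto(z,x-tz)$ joins it to the transposition. This proves the first statement.

The other composite, which starts from $\T(N)\otimes\M(N,-u)$, is given by $(y,z)\mapsto(y-z,\sigma(y,z),z)$. The map $\sigma'(z,y)=-\sigma(y,z)$ satisfies \eqref{diff} for $-u$. So, up to reordering the factors and the automorphism $-1$ of $(N\oplus N^\vee,q)$, this is the map $F$ for $-u$. Thus both triangle composites are isomorphisms, which implies the duality.
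\end{proof}

\subsection{Free cases}
Suppose that all markings are narrow and that $A=\pi_*E$ and $B=R^1\pi_*E$ are locally free. Over a tower, $[0:A\to B]$ is a presentation, and the Witten map $\sigma(\rho)=\sigma_\rho$ makes it a chart. Let $\theta_B:\T(B)\to\T(B^\vee)$ be $\vartheta_B$ followed by restriction to $0\oplus B^\vee$. It is an isomorphism by Lemma \ref{dimred} for $B^\vee$. From the definition,
\begin{equation}\label{free}
c(\cC)=\sigma^*\circ\theta_B:\T(B)\lra\T(A).
\end{equation}
If $A=0$, we may deform $\sigma$ to zero by (E4). Then $c(\cC)$ is the restriction of $\T(B)$ to the zero section, which is the Euler class of $B$. This completes the proof of Definition-Theorem \ref{thmA}.

Now let $k$ be a perfect field, so that the endomorphism ring of $\one\in\SH(k)$ is $\GW(k)$ \cite{Mor}. Let $W$ be non-degenerate and quasi-homogeneous on $V=k^n$. Its quadratic Milnor number $\mu(W)\in\GW(k)$ is the local $\Ao$-degree of $dW$ at the origin. By \cite{KW} it is the class of the Eisenbud--Khimshiashvili--Levine form on the Jacobian ring. Its rank is the Milnor number, and for $k=\RR$ its signature is the degree of the real gradient.

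\begin{proof}[Proof of Theorem \ref{thmC}(1)]
Let $C$ be an elliptic curve with a nonzero differential $\eta$. Take $E=V\otimes\cO_C$ with the potential $W\eta$. By Theorem \ref{forget}, this LG curve has the same class as a point of $\barM_{1,1}(G)$, namely the $d$-th root stack of $C$ at the origin $o$ with the bundles $V_\delta\otimes\cO(\frac\delta d o)$.

Here $A=V$, the trace identifies $B$ with $V$, and $\sigma=dW$. The compactly supported cohomology of a vector space is its cohomology with supports at the origin. So $(dW)^*$ is multiplication by $\mu(W)$, and \eqref{free} gives
\[
\Psi c(\cC)=\Psi(\theta_V)\cdot\mu(W).
\]
By Theorem \ref{dual}, the Euler characteristic of $\M(V,W)$ is the composite of $\kappa$, the transposition and $\Delta^*$. This is the pullback of $\vartheta_V$ along $y\mapsto(0,-dW(y))$. Its image under $\Psi$ in $\GW(k)$ is $\Psi(\theta_V)\,\langle-1\rangle^n\mu(W)$.

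The polynomials $x^4+y^4$ and $x^4-6x^2y^2+y^4=\operatorname{Re}(x+iy)^4$ define real LG spaces with the same weights and the same group $\mu_4$. Their real gradients have degrees $1$ and $-3$. As units of $\GW(\RR)$ have signature $\pm1$, their classes differ.
\end{proof}

\section{Comparison with other constructions}

In this section $W$ is quasi-homogeneous. After passing to a tower, we fix a homogeneous chart.

\subsection{Comparison with Fan--Jarvis--Ruan's construction}
Let $S$ be a quasi-projective scheme over $\CC$. Betti realization takes $\SH(S)$ to sheaves of spectra on $S(\CC)$. It commutes with tensor products and with $y^*$, $y_!$ and $y_\sharp$ \cite{Ay}. For a space $y:Y\to S(\CC)$ we write $\Gamma_c(Y)=y_!\one$. Choose a hermitian metric on $B$, and let $\beta^\dagger\in B$ be the vector dual to $\beta\in B^\vee$.

\begin{prop}\label{betti}
The Betti realization of $\Psi(\cH)$ is $\Gamma_c(\{\operatorname{Re}w\le0\})$. That of $\Psi c(\cC)$ is the pullback along the Witten map
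\begin{equation}\label{witten}
s-\sigma^\dagger:\{a\in A\mid\operatorname{Re}w(\ev(a))\le0\}\lra B,
\end{equation}
which is proper.
\end{prop}

\begin{proof}
Let $j$ be the inclusion of $S(\CC)\times\{\operatorname{Re}t>0\}$ in $S(\CC)\times\CC$, and let $i$ be that of its complement. Let $X$ be a sheaf such that $j^*X$ is pulled back from $S(\CC)$. As the half plane is contractible, $i_1^*j_!j^*X\to p_\sharp j_!j^*X$ is an isomorphism. So $\Psi(j_!j^*X)=0$, and
\[
\Psi(X)\cong\Psi(i_*i^*X)=p_!i_*i^*X,
\]
naturally in $X$. This applies to $X=h_!\one$ for $h$ quasi-homogeneous, since scaling trivializes $h$ over the half plane. Hence $\Psi\M(Y,h)$ realizes to $\Gamma_c(\{\operatorname{Re}h\le0\})$, compatibly with proper pullbacks.

On $\{\operatorname{Re}q\le0\}\subset B\oplus B^\vee$ we have
\[
|b-\beta^\dagger|^2=|b|^2+|\beta|^2-2\operatorname{Re}\beta(b)\ \ge\ |b|^2+|\beta|^2 .
\]
So $r(b,\beta)=b-\beta^\dagger$ is a proper retraction of this set onto $B$. Thus $r^*$ is a right inverse of the isomorphism in Lemma \ref{dimred}, and it realizes $\Psi(\vartheta_B)$. Finally, $r\circ f$ is the map \eqref{witten}.
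\end{proof}

By duality, the compactly supported cohomology of $\{\operatorname{Re}w\le0\}$ is the homology of the pair $(P,\{\operatorname{Re}w>0\})$. This is the space of Lefschetz thimbles used in \cite{FJR2}.

In the narrow case $\sigma(s)=0$, so all the maps $s+e^{i\phi}\sigma^\dagger:A\to B$ are proper, and \eqref{witten} is properly homotopic to $s+\sigma^\dagger$. By \cite[Lemmas 5.3 and 5.8]{CLL}, the resolution and the cosection used there form a chart, up to the sign of $\sigma$. By \cite[Thm.~4.1.8(5)]{FJR1}, the class of Fan--Jarvis--Ruan is $(-1)^{\rank K}$ times the localized Euler class of $s+\sigma^\dagger$.

To pass from schemes to $M=\barM_{g,\ell}(G)$, we use that $M$ is a quotient stack as in \S2.3. In any given degree, its cohomology and its Chow group agree with those of a smooth quasi-projective scheme that is smooth over $M$, namely an approximation to the Borel construction. This proves Theorem \ref{thmB}(1).

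\subsection{Comparison with cosection localization}
We first show that the class defined by $\vartheta_B$ on the isotropic cone is supported at the vertex.

\begin{lemm}\label{cone}
Let $y:Q\to S$ be a closed subcone of a vector bundle, with vertex $o:S\to Q$. Then the natural map $o^!\one_Q\to y_!\one_Q$ is an isomorphism in $\SH(S)$.
\end{lemm}

\begin{proof}
The cofiber is $y_!j_*\one$, where $j$ is the inclusion of $Q-o(S)$. For a vector bundle it vanishes, by purity and homotopy invariance. In general, let $\lambda:\tilde Q\to\PP(Q)$ be the tautological line bundle. Then $j$ is the inclusion $\tilde\jmath$ of the complement of the zero section in $\tilde Q$, followed by a proper map $\tilde Q\to Q$. So $y_!j_*\one$ is the direct image of $\lambda_!\tilde\jmath_*\one=0$.
\end{proof}

Let $Q=q^{-1}(0)\subset B\oplus B^\vee$. Restricting $\vartheta_B$ to $Q$ and applying $\Psi$ gives a map $\T(B)\to y_!\one_Q$. By Lemma \ref{cone} it lifts uniquely to
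\[
\tau_B:\T(B)\lra o^!\one_Q .
\]
This is a cohomology class on $Q$ with supports in the vertex and with coefficients in $\Th(B)$. By the uniqueness, it commutes with base change, and its restriction to $B\oplus0$ is the Thom class. By \eqref{mult} and Lemma \ref{cone}, the restriction of $\tau_{B\oplus B'}$ to $Q\times_SQ'$ is $\tau_B\cdot\tau_{B'}$.

Now let $B$ be a bundle on any base $Y$, with a section $s$ and a cosection $\sigma$ such that $\sigma(s)=0$. Pulling back along $(s,\sigma):Y\to Q$, we define
\[
e(B,s,\sigma)=(s,\sigma)^*\tau_B ,
\]
a class with supports in $Y(s,\sigma)=\{s=\sigma=0\}$. It commutes with pullbacks and is multiplicative in direct sums.

\begin{lemm}\label{rules}
Let $Y$ be a $k$-scheme with an ample line bundle. Let $\EE$ be an oriented ring spectrum over $k$, whose formal group law has inverse $\iota(x)$, and put $\upsilon(x)=\iota(x)/x$.
\begin{enumerate}
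\item If $\sigma=0$, then $e(B,s,\sigma)$ is the localized top Chern class $c_{\mathrm{top}}(B,s)$.
\item Suppose the image of $\sigma$ is $\cO(-D)$ for an effective Cartier divisor $D$, and let $B'=\ker\sigma$. Then $s$ is a section of $B'$, and in $\EE$-cohomology with supports
\[
e(B,s,\sigma)=c_{\mathrm{top}}(B',s)\cdot\upsilon\bigl(c_1(\cO(D))\bigr)\cdot c_1(\cO(D),1).
\]
\end{enumerate}
\end{lemm}

\begin{proof}
Part (1) holds because $\tau_B$ restricts to the Thom class. For (2) put $L=\cO(-D)$. Over a tower $B=B'\oplus L$, so that $e(B,s,\sigma)=c_{\mathrm{top}}(B',s)\cdot e(L,0,\sigma)$.

The restriction of $\tau_L$ to $0\oplus L^\vee$ is the Thom class of $L^\vee$ times a class $\upsilon_L\in\EE^{0,0}(Y)$, which is natural in $L$. Restricting $\tau_L$ to the vertex through each of the two axes gives $c_1(L)=\upsilon_L\cdot c_1(L^\vee)$. Applied to all the spaces $\PP^m$, this forces $\upsilon_L=\upsilon(c_1(L^\vee))$ for their tautological bundles. By Jouanolou's trick, every line bundle is a pullback of one of these over a tower.
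\end{proof}

We return to our chart. Let $z:Z=w^{-1}(0)\to S$ be the zero fiber of $w$ in $P$, and let $Y=\ev^{-1}(Z)\subset A$. On $Y$ we have $\sigma(s)=0$, and the underlying set of $Y(s,\sigma)$ is the zero section $S$. Restricting $c(\cC)$ from $P$ to $Z$ and applying $\Psi$ gives a map $\one\to\T(K)\otimes z_!\one_Z$. A Borel--Moore class $\alpha$ of $Z$ over $S$ is a map from $z_!\one_Z$ to a twist of $\EE$. So we can compose the two, and we denote the result by $\langle c(\cC),\alpha\rangle$. We refer to \cite{Dg} for cap products and the projection formula.

\begin{lemm}\label{cap}
We have $\langle c(\cC),\alpha\rangle=e(B,s,\sigma)\cap\ev^*\alpha$.
\end{lemm}

\begin{proof}
The map $f$ restricts to a finite map $Y\to Q$. So by (E1), the restricted class is the pullback of the image of $\tau_B$ in the compactly supported cohomology of $Q$. Proper pullback is compatible with the passage from supports in the vertex to compact supports. Hence the restricted class is the image of $e(B,s,\sigma)$ in the compactly supported cohomology $\T(A_0)\otimes z_!\one_Z$ of $Y=A_0\times_SZ$. On this object $\ev^*\alpha$ is $1\otimes\alpha$.
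\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}(2)]
All the classes involved commute with smooth pullback. So, as in \S5.1, we may assume that $S$ is a smooth quasi-projective scheme. Chow groups and singular Borel--Moore homology are the Borel--Moore theories of oriented spectra with $\upsilon=-1$; for Chow groups see \cite{J1}.

Let $j$ be the inclusion of $\{\sigma=0\}$ in $Y$. Let $b:\tilde Y\to Y$ be the blow-up of this locus, or its normalization, with exceptional divisor $D$. For a class $\xi=b_*\zeta+j_*\eta$, the projection formula and Lemma \ref{rules} give
\begin{equation}\label{KL}
e(B,s,\sigma)\cap\xi=-\,b_*\bigl(D\cdot c_{\mathrm{top}}(B',s)\cap\zeta\bigr)+c_{\mathrm{top}}(B,s)\cap\eta .
\end{equation}
Kiem and Li write the image of an intersection homology class in the form $b_*\zeta+j_*\eta$, and define their map $s^!_\sigma$ by the right side of \eqref{KL} \cite[\S3.1]{KL2}. By Lemma \ref{cap} we obtain $\langle c(\cC),\alpha\rangle=s^!_\sigma(\ev^*\alpha)$ for every intersection homology class $\alpha$ of $Z$.

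In the narrow case $Y=A$, and we take $\xi=[A]$ in the Chow group. The right side of \eqref{KL} is then the cosection localized Gysin map of \cite{KL1}, applied to the normal cone of $s^{-1}(0)$ in $A$; see the proof of \cite[Lemma 5.14]{CLL}. By \cite[Lemma 5.8]{CLL} this is the class of Chang--Li--Li. By \cite[Prop.~5.10]{CLL} it is the class of Polishchuk--Vaintrob.
\end{proof}

\subsection{Comparison with Chiodo's and Polishchuk--Vaintrob's constructions}
Let $S$ be a regular scheme with an ample line bundle, and let $\EE$ be algebraic $K$-theory, oriented by $c_1(L)=1-[L^\vee]$. Its Borel--Moore theory over $S$ is $G$-theory \cite{J2}.

The Koszul factorization $\Lambda=(\wedge^\bullet B^\vee,\ \iota_s+\sigma\wedge)$ of $w\circ\ev$ restricts to a two-periodic complex on $Y$. It is locally contractible away from $Y(s,\sigma)$. So it defines a homomorphism
\[
\chi_\Lambda:G_0(Y)\lra G_0(Y(s,\sigma)),\qquad[\cF]\longmapsto[H^+(\Lambda\otimes\cF)]-[H^-(\Lambda\otimes\cF)];
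\]
see \cite{Ch,OS}. In the narrow case $\chi_\Lambda(\cO_A)$ is Chiodo's class. The following is Theorem \ref{thmB}(3).

\begin{prop}\label{Kth}
For every $\alpha\in G_0(Z)$ we have $\langle c(\cC),\alpha\rangle=\chi_\Lambda(\ev^*\alpha)$ in $K_0(S)$.
\end{prop}

\begin{proof}
By Lemma \ref{cap}, it suffices to show that $\chi_\Lambda$ is the cap product with $e(B,s,\sigma)$. Both operations commute with pullback to towers, which is bijective on $G_0$. Both commute with pushforward along a projective morphism $b$. For $\chi_\Lambda$ this follows from the two spectral sequences with terms $R^ib_*H^\pm(\Lambda\otimes\cF)$ and $H^\pm(\Lambda\otimes R^ib_*\cF)$, which have finitely many values of $i$ and the same limit.

By noetherian induction, $G_0(Y)$ is generated by the classes $[\cO_{Y'}]$ of integral subschemes on which $\sigma$ vanishes, and by the classes $b_*[\cO_{\tilde Y'}]$, where $\tilde Y'$ is the blow-up of any other integral subscheme along $\sigma=0$. So it is enough to compare the two operations on the structure sheaf in the two cases of Lemma \ref{rules}.

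In case (1), $\Lambda$ is the Koszul complex of $s$, which represents $c_{\mathrm{top}}(B,s)$. In case (2) we may assume that $B=B'\oplus\cO(-D)$. Then $\Lambda$ is the tensor product of the Koszul complex of $(B',s)$ with $[\cO\to\cO(D)]$, placed in degrees $0$ and $1$. The latter has class $-[\cO(D)]\cdot c_1(\cO(D),1)$. Since $\upsilon(c_1(\cO(D)))=-[\cO(D)]$, this agrees with Lemma \ref{rules}(2).
\end{proof}

\subsection{Primes dividing the order of the group}
A diagonal group $G\subset\Gm^n$ is defined over $\ZZ$, and so are $G$-spin structures on smooth curves. The precise form of Theorem \ref{thmC}(2) is the following.

\begin{prop}
Consider an LG space over $\QQ$ with $G\subset\Gm^n$ and with weights $\delta_j<d/2$. Let $p$ be a prime dividing $|G|$. There is a $G$-spin structure on an elliptic curve over a finite flat $\ZZ_p$-scheme $S$ such that the $K$-theoretic Witten class of $S[1/p]$ does not extend to $S$.
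\end{prop}

\begin{proof}
Take an elliptic curve over $\ZZ_p$ with an invariant differential that generates $\omega$. Let $S$ be the identity component of the $p$-torsion of its Jacobian. It is a local scheme, finite and flat of degree at least $p$. The Poincar\'e bundle $L$ satisfies $L^p\cong\cO$, so it defines a $\mu_p$-torsor on the curve over $S$. The group $G$ contains $\mu_p$, embedded by $t\mapsto(t^{a_1},\dots,t^{a_n})$ with some $a_j$ prime to $p$. Twisting the trivial spin structure by our torsor gives a $G$-spin structure with $E=\bigoplus L^{a_j}$.

At a geometric point of $S[1/p]$, let $I$ be the set of $j$ for which $L^{a_j}$ is trivial. The other summands have no cohomology. So we are in the free case, and $\sigma$ is the gradient of the restriction $W_I$ of $W$ to the variables in $I$. Since $W_I$ is non-degenerate, the cohomology of $\Lambda$ is its Jacobian ring, placed in degree $|I|$. By Proposition \ref{Kth} the class has rank
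\[
\prod_{j\in I}\Bigl(1-\frac d{\delta_j}\Bigr).
\]
At the origin $I$ is the whole set of indices, and at any other point it is a proper subset. Each factor has absolute value greater than $1$, so the ranks differ. But all these points specialize to the closed point of $S$, so a class defined on $S$ has the same rank at each of them.
\end{proof}

\end{document}
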